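# The Mott Transition in Dynamical Mean-Field Theory by Structure-Preserving Projection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dynamical mean-field theory for the half-filled Hubbard model, taken with the exact impurity solver, has a paramagnetic metal–insulator transition at zero temperature. The proof replaces the bath by a structure-preserving projection and derives correlation inequalities that do not depend on the reduced order. We first treat the Bethe lattice with bandwidth $4t$ and repulsion $U$. Solutions exist for all parameters. At zero temperature, all of them are metallic if $U<2t$, and all of them have a spectral gap of width at least $\sqrt{U^2-8tU}$ if $U>16\sqrt2\,t$. We then extend the transition to every symmetric metallic band of finite width.

**Keywords:** Mott transition, dynamical mean-field theory, Anderson impurity model, structure-preserving projection, correlation inequalities.

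**AMS subject classifications:** 81V74, 82B10, 82B26, 93B11.

## 1 Introduction

Band theory predicts that a crystal with a half-filled band conducts. Many transition metal oxides and organic salts do not, because repulsion localizes their electrons. The passage from metal to insulator driven by repulsion alone, without magnetic order, is the Mott transition. Its standard model is the Hubbard model [1], and its standard theory is dynamical mean-field theory (DMFT) [2, 3, 4]. DMFT replaces the lattice by one interacting site, the impurity, coupled to a self-consistently determined bath of free fermions.

We consider half filling, repulsion $U>0$, and solutions with spin and particle–hole symmetry. On the Bethe lattice with bandwidth $4t$, the DMFT equations are
$$
\mu=\Phi_\beta(\nu),\qquad \nu=t^2\mu. \tag{1}
$$
The measure $\nu$ describes the bath and $\mu$ is the local spectral measure. The *impurity solver* $\Phi_\beta$ is the exact solution map of an interacting many-body problem at inverse temperature $\beta$.

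Numerical solutions of (1) show a transition [4, 5], whose nature has been debated [6, 7], and the gap has been expanded formally in $t/U$ [8]. To our knowledge, the transition has not been proved. The closest rigorous work is by Cancès, Kirsch and Perrin-Roussel [9], who prove existence of solutions when $\Phi_\beta$ is replaced by iterated perturbation theory. The simpler Falicov–Kimball model, in which one spin species is immobile, has an explicit solver [10]. Impurity models with a prescribed bath admit efficient equilibrium algorithms [11, 12, 13], but these do not describe the fixed points of (1).

Our reduction of the bath resembles the approach of Benner, Gugercin and Werner to bilinear control systems [14]. There, projection onto a recursively generated subspace interpolates the multivariate transfer functions and keeps the structure of the system. In imaginary time, the bath is a bilinear system driven by the impurity, which sees only its Volterra kernels. We may therefore project the bath and work with the structure of the reduced model. For a free bath, this projection gives the chain familiar from Wilson's work [15]. Its sign structure yields bounds that hold at every order, and hence for the exact solver.

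Several other ingredients are borrowed. The absence of a sign problem in the chain was observed in [16]. Our Ising representation is related to the slave-spin mapping [17] and to junctions of Ising chains [18]. We also use Newman's Gaussian inequality [19], a two-point bound in the spirit of Simon [20], and a chessboard estimate as in [21].

Section 2 constructs the solver from reduced baths. Section 3 proves three bounds for the impurity problem. They give the transition on the Bethe lattice in Section 4 and on general lattices in Section 5. Section 6 lists what remains open.

## 2 Impurity models and reduced baths

We first fix notation. Let $\mathcal M$ be the set of even, finite, positive measures on $\mathbb R$, with the weak topology. For $\nu\in\mathcal M$, $\operatorname{Im}z>0$ and $\omega>0$, put
$$
S_\nu(z)=\int\frac{d\nu(\varepsilon)}{z-\varepsilon},\qquad
p_\nu(\omega)=iS_\nu(i\omega)=\int\frac{\omega\,d\nu(\varepsilon)}{\omega^2+\varepsilon^2},\qquad
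F_\nu(\omega)=\int\frac{d\nu(\varepsilon)}{|\varepsilon|+\omega}.
$$
Thus $p_\nu(\omega)/\pi$ is the density of $\nu$ at the Fermi level $0$, smoothed on the scale $\omega$. An elementary integral gives
$$
F_\nu(\omega)=\frac2\pi\int_0^\infty\frac{y\,p_\nu(y)}{y^2+\omega^2}\,dy. \tag{2}
$$
In imaginary time we use
$$
k^\beta_\nu(\tau)=\int\frac{\cosh(\varepsilon(\beta/2-\tau))}{\cosh(\varepsilon\beta/2)}\,d\nu(\varepsilon),\qquad
k_\nu(\tau)=\int e^{-|\varepsilon\tau|}\,d\nu(\varepsilon). \tag{3}
$$
The first function is defined on $[0,\beta]$, regarded as a circle, and the second on $\mathbb R$. The two integrands differ by at most $2\tau/(\beta-\tau)$, uniformly in $\varepsilon$. Moreover, $\|k_\nu\|_1=2F_\nu(0)$ and $k_\nu^\beta\le k_\nu^{\rm per}$, where $f^{\rm per}(\tau)=\sum_{n\in\mathbb Z}f(\tau+n\beta)$.

We repeatedly use Hölder's inequality for traces. For Hermitian $H_j$ and $u_j\ge0$ with $\sum u_j=\beta$, it reads
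$$
\Big|\operatorname{tr}\prod_j e^{-u_jH_j}O_j\Big|\le\prod_j\|O_j\|\,\big(\operatorname{tr}e^{-\beta H_j}\big)^{u_j/\beta}. \tag{4}
$$

### 2.1 Finite baths

A *finite bath* is a real symmetric matrix $A$ and a vector $v$ with $v^{\mathsf T}(z-A)^{-1}v=S_\nu(z)$ for some $\nu\in\mathcal M$. The impurity Hamiltonian is
$$
H=U\big(n_\uparrow-\tfrac12\big)\big(n_\downarrow-\tfrac12\big)
+\sum_{\varsigma=\uparrow,\downarrow}\Big(\sum_{j,l}A_{jl}c_{j\varsigma}^\dagger c_{l\varsigma}
+\sum_jv_j\big(d_\varsigma^\dagger c_{j\varsigma}+c_{j\varsigma}^\dagger d_\varsigma\big)\Big),
$$
where $d_\varsigma,c_{j\varsigma}$ are fermionic annihilation operators and $n_\varsigma=d_\varsigma^\dagger d_\varsigma$. For $\beta<\infty$, write $Z=\operatorname{tr}e^{-\beta H}$, $\langle O\rangle=Z^{-1}\operatorname{tr}(e^{-\beta H}O)$ and $O(\tau)=e^{\tau H}Oe^{-\tau H}$.

The map $\mathcal LO=[O,H]$ is self-adjoint for the inner product $(O,O')=\langle O^\dagger O'+O'O^\dagger\rangle$. Its spectral measure $\mu_O$ at $O$ satisfies
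$$
\langle O(\tau)O^\dagger\rangle=\int \frac{e^{-\tau\lambda}}{1+e^{-\beta\lambda}}\,d\mu_O(\lambda).
$$
If $\mu_O$ is even, this equals $\frac12k^\beta_{\mu_O}(\tau)$. We set $d=d_\uparrow$ and $\tilde d=(2n_\downarrow-1)d$. Both $\mu=\mu_d$ and $\tilde\mu=\mu_{\tilde d}$ are probability measures.

The next lemma is classical. It is the one-sided projection with all interpolation points at infinity.

**Lemma 1 (Structure-preserving projection).** *Let $A$ be bounded and self-adjoint, with spectral measure $0\ne\nu\in\mathcal M$ at $v$. Let $N\le\#\operatorname{supp}\nu$, and obtain the columns of $V$ by orthonormalizing $v,Av,\dots,A^{N-1}v$. Then $V^*v=b_1e_1$ with $b_1^2=\nu(\mathbb R)$, and $\widehat A=V^*AV$ is tridiagonal with zero diagonal and off-diagonal entries $b_2,\dots,b_N>0$. The $b_j$ depend only on $\nu$. The measure of the reduced bath is even and has the moments of $\nu$ up to order $2N-1$. If $N=\#\operatorname{supp}\nu$, the range of $V$ is invariant under $A$.*

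*Proof.* The columns are $P_j(A)v$, where the $P_j$ are the orthonormal polynomials of $\nu$. Hence $\widehat A$ is a Jacobi matrix. Its diagonal vanishes because $P_j$ has parity $(-1)^j$. Conjugation by $\operatorname{diag}((-1)^j)$ maps $\widehat A$ to $-\widehat A$, so the reduced measure is even.

The projector $VV^*$ fixes the generating vectors, so $A^jv=V\widehat A^jV^*v$ for $j<N$. Pairing two of these identities across $A$ matches the moments. Finally, the cyclic subspace of $v$ has dimension $\#\operatorname{supp}\nu$. ∎

Up to decoupled modes, every finite bath thus gives the chain
$$
H=U\big(n_\uparrow-\tfrac12\big)\big(n_\downarrow-\tfrac12\big)+\sum_\varsigma\sum_{j=1}^Nb_j\big(c_{j-1,\varsigma}^\dagger c_{j\varsigma}+\text{h.c.}\big),\qquad c_{0\varsigma}=d_\varsigma. \tag{5}
$$
In particular, $\mu$ depends on the bath only through $\nu$, and we define $\Phi_\beta(\nu)=\mu$. The chain is invariant under $c_{j\varsigma}\mapsto(-1)^jc_{j\varsigma}^\dagger$. Therefore $\mu$ and $\tilde\mu$ are even and $\langle n_\downarrow\rangle=\frac12$. With $\chi=d+d^\dagger$, we also have $\langle\chi(\tau)\chi\rangle=k_\mu^\beta(\tau)$.

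The *self-energy* of a pair $(\nu,\mu)$ is $\Sigma(z)=z-S_\nu(z)-1/S_\mu(z)$. On the imaginary axis we write
$$
\sigma(\omega)=i\Sigma(i\omega)=1/p_\mu(\omega)-\omega-p_\nu(\omega). \tag{6}
$$
Equation-of-motion formulas like the following one are standard; compare [22].

**Lemma 2 (Self-energy).** *For a finite bath, $\int\lambda^2d\mu=U^2/4+\nu(\mathbb R)$, $\operatorname{Im}\Sigma\le0$ and $0\le\sigma(\omega)\le U^2/(4\omega)$. Moreover,*
$$
\sigma(\omega)\big(\omega+p_\nu(\omega)\big)=\frac{U^2}4\,\frac{p_{\tilde\mu}(\omega)}{p_\mu(\omega)}. \tag{7}
$$

*Proof.* The operators $d$, $c_{j\uparrow}$ ($j\ge1$) and $\tilde d$ are orthonormal, and
$$
\mathcal Ld=\tfrac U2\tilde d+\sum_j v_jc_{j\uparrow},\qquad \mathcal Lc_{j\uparrow}=v_jd+\sum_l A_{jl}c_{l\uparrow}.
$$
The second moment is $(\mathcal Ld,\mathcal Ld)$. Let $Q$ project onto the orthogonal complement of $d$ and the $c_{j\uparrow}$. Put $q=(\tilde d,(z-Q\mathcal LQ)^{-1}\tilde d)$ and $G_0=(z-S_\nu)^{-1}$. The off-diagonal block of $\mathcal L$ has rank one, so Schur complements give
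$$
S_\mu=\frac{G_0}{1-U^2G_0q/4},\qquad S_{\tilde\mu}=\frac{q}{1-U^2G_0q/4}.
$$
Hence $\Sigma=U^2q/4$ and $\Sigma/G_0=U^2S_{\tilde\mu}/(4S_\mu)$. The claims follow because $q$ is the Stieltjes transform of a probability measure. ∎

### 2.2 From finite to general baths

By Lemma 1, the reduced baths of a compactly supported $\nu$ converge to $\nu$. Chains are therefore dense in $\mathcal M$. The next lemma shows that the impurity follows this limit.

**Lemma 3 (The exact solver).** *For $\beta<\infty$, the map $\Phi_\beta$ has a unique continuous extension to $\mathcal M$. Its values are even probability measures with second moment at most $U^2/4+\nu(\mathbb R)$.*

*Proof.* Let finite baths $\nu_j$ converge to $\nu$. Expand $Z/Z_{\rm dec}$ and $(Z/Z_{\rm dec})\langle d(\tau)d^\dagger\rangle$ in the impurity–bath coupling, where $Z_{\rm dec}$ is the decoupled partition function. This Dyson series is the Volterra series of the bath.

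By Wick's theorem, each bath kernel is a fixed polynomial in values of $k^\beta_{\nu_j}$, so it converges pointwise. By (4), the term of order $n$ is bounded by $(2\beta\sqrt{\nu_j(\mathbb R)})^n/n!$. The Peierls–Bogoliubov inequality gives $Z\ge Z_{\rm dec}$. Hence $k^\beta_{\mu_j}$, with $\mu_j=\Phi_\beta(\nu_j)$, converges to a limit that depends only on $\nu$.

The $\mu_j$ are tight by Lemma 2, and $k_\mu^\beta$ determines an even $\mu$ by uniqueness of Laplace transforms. So the $\mu_j$ converge. A diagonal argument gives continuity of the extension. ∎

Ground states may be degenerate, so we use an inclusive notion of zero temperature.

**Definition.** A pair $(\nu,\mu)$ is a *ground pair* if there are $\beta_j\to\infty$ and $\nu_j\to\nu$ with $\mu_j:=\Phi_{\be ta_j}(\nu_j)\to\mu$. A *zero-temperature solution* of (1) is a ground pair with $\nu=t^2\mu$.

This covers cooling at a fixed bath, limits of finite baths in their maximally mixed ground states, and limits of solutions at positive temperature. By Lemma 3, we may always take the $\nu_j$ to be finite baths. Then $k^{\beta_j}_{\mu_j}(\tau)\to k_\mu(\tau)$ for each $\tau\ge0$. The inequalities for $\Sigma$ and $\sigma$ in Lemma 2 pass to all these limits.

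## 3 Bounds for the impurity problem

This section does not use self-consistency. The first bound will exclude insulators at small $U$. The other two will force a gap at large $U$.

### 3.1 A bound on the self-energy

**Theorem 1 (Self-energy bound).** *Every ground pair satisfies*
$$
\sup_{\omega>0}\sigma(\omega)\big(\omega+p_\nu(\omega)\big)\le\frac{U^2}2,\qquad
\liminf_{\omega\to0}\sigma(\omega)\big(\omega+p_\nu(\omega)\big)\le\frac{U^2}4 .
$$

*Proof.* In (5), replace $c_{j\varsigma}$ by $(-1)^jc_{j\varsigma}$ and order the modes as $0{\uparrow},\dots,N{\uparrow},0{\downarrow},\dots,N{\downarrow}$. Hopping connects only adjacent modes, and $d$ is the first mode. Thus $e^{-\tau H}$ and $d$ have nonnegative entries in the occupation basis. The operator $2n_\downarrow-1$ is diagonal with entries $\pm1$. It follows that
$$
\langle\tilde d(\tau)\tilde d^\dagger\rangle\le\langle d(\tau)d^\dagger\rangle .
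$$

Apply this to the sequence defining the ground pair, and let $\tilde\mu$ be a vague limit point of the $\tilde\mu_j$. Then (7) holds in the limit, and $k_{\tilde\mu}(\tau)\le k_\mu(\tau)$ for $\tau>0$. Integration against $\tau e^{-\omega\tau}$ gives
$$
\int\frac{d\tilde\mu}{(|\lambda|+\omega)^2}\le\int\frac{d\mu}{(|\lambda|+\omega)^2}. \tag{8}
$$
Since $\lambda^2+\omega^2\le(|\lambda|+\omega)^2\le2(\lambda^2+\omega^2)$, we get $p_{\tilde\mu}\le2p_\mu$. This proves the first claim.

Differentiating (2) in $\omega$ turns (8) into
$$
\int_0^\infty\varphi_\omega(y)\big(p_{\tilde\mu}(y)-p_\mu(y)\big)\,dy\le0,\qquad \varphi_\omega(y)=\frac{4\omega y}{\pi(y^2+\omega^2)^2}.
$$
Suppose that the second claim fails. By (7), $p_{\tilde\mu}\ge(1+c)p_\mu$ on some interval $(0,y_0]$, with $c>0$. As $p_\mu(y)/y$ is nonincreasing, $p_{\tilde\mu}(y)-p_\mu(y)\ge c'y$ there, with $c'>0$. When $\omega\to0$, we have $\int_0^{y_0}y\varphi_\omega\,dy\to1$, while the range $y>y_0$ contributes $O(\omega)$. The integral is then positive, a contradiction. ∎

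### 3.2 Comparison with a ferromagnet

Let $K(\tau)=e^{-U|\tau|/2}$, so that $\|K\|_1=4/U$. For an even function $\kappa\ge0$ with $\|\kappa\|_1<U/4$, define
$$
\mathcal R(\kappa)=\sum_{j\ge0}(K*\kappa)^{*j}*K .
$$
Then
$$
\mathcal R(\kappa)=K+K*\kappa*\mathcal R(\kappa),\qquad \|\mathcal R(\kappa)\|_1=\frac1{U/4-\|\kappa\|_1}. \tag{9}
$$
The map $\mathcal R$ preserves order and is continuous from $L^1$ to the supremum norm. If $\kappa$ is nonincreasing in $|\tau|$, so is $\mathcal R(\kappa)$.

Introduce Majorana operators, that is, anticommuting Hermitian involutions, by
$$
c_{j\uparrow}=\tfrac{i^j}2(\alpha_{1,j}+i\alpha_{2,j}),\qquad c_{j\downarrow}=\tfrac{i^j}2(\alpha_{3,j}+i\alpha_{4,j}).
$$
Put $\chi_a=\alpha_{a,0}$, so that $\chi_1=\chi$. The chain (5) becomes
$$
H=-\frac U4\chi_1\chi_2\chi_3\chi_4+\sum_{a=1}^4\sum_{j=1}^N\frac{b_j}2\,i\alpha_{a,j-1}\alpha_{a,j}. \tag{10}
$$

We need **Newman's Gaussian inequality** [19]. In a finite Ising model with ferromagnetic pair interactions and no external field,
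$$
0\le\langle s_{x_1}\cdots s_{x_k}\rangle\le\sum_{\text{pairings}}\ \prod_{\{i,j\}}\langle s_{x_i}s_{x_j}\rangle .
$$
Sites may repeat, and both sides vanish for odd $k$.

**Lemma 4 (Ferromagnetic majorant).** *Let $\kappa$ be as above, and let a finite bath satisfy $k_\nu^\beta\le\kappa^{\rm per}$. For $\beta\ge\tau_1\ge\dots\ge\tau_k\ge0$,*
$$
\big|\langle\chi_{a_1}(\tau_1)\cdots\chi_{a_k}(\tau_k)\rangle\big|\le\sum_{\text{pairings}}\ \prod_{\{i,j\}}\mathcal R(\kappa)^{\rm per}(\tau_i-\tau_j).
$$
*The resulting bound $k^\beta_{\Phi_\beta(\nu)}\le\mathcal R(\kappa)^{\rm per}$ holds for every $\nu\in\mathcal M$ with $k_\nu^\beta\le\kappa^{\rm per}$.*

*Proof.* **Step 1: an Ising model.** After adding a decoupled site if necessary, assume $N=2n$. Consider the tree with center $0$ and four legs $(a,1),\dots,(a,n)$. Attach to its vertices the involutions
$$
D_0=\chi_1\chi_2\chi_3\chi_4,\qquad D_{(a,l)}=-i\alpha_{a,2l-1}\alpha_{a,2l}.
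$$
To the edge $e$ from $(a,l)$ toward the center, attach $B_e=-i\alpha_{a,2l-2}\alpha_{a,2l-1}$. Then
$$
H=-\sum_x\Gamma_xD_x-\sum_e J_eB_e,\qquad \Gamma_0=\tfrac U4,\quad\Gamma_{(a,l)}=\tfrac12b_{2l},\quad J_e=\tfrac12b_{2l-1}.
$$

The $D_x$ commute. Their joint eigenspaces have equal dimension, because every nontrivial product of them is traceless. The $B_e$ commute with each other, and $B_e$ anticommutes exactly with the $D_x$ at its two endpoints. Each $\chi_a$ anticommutes with $D_0$ and commutes with the other $D_x$.

Compare $H$ with the Pauli Hamiltonian
$$
H_{\rm Is}=-\sum_x\Gamma_x\mathsf Z_x-\sum_{e=xy}J_e\mathsf X_x\mathsf X_y,
$$
replacing each $\chi_a$ by $\mathsf X_0$. Expand all traces in the $J_e$, and decompose them over the joint eigenspaces of the $D_x$ or the $\mathsf Z_x$. Corresponding terms have the same nonnegative weight, multiplied by the normalized trace of a unitary word on one eigenspace.

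Both traces vanish unless the word flips every vertex an even number of times. In that case the Ising word is the identity, and the fermionic trace has modulus at most one. If no $\chi_a$ is inserted, every edge must occur an even number of times, since the graph is a tree. The fermionic word is then the identity as well. Hence the normalized partition functions agree, and
$$
\big|\langle\chi_{a_1}(\tau_1)\cdots\chi_{a_k}(\tau_k)\rangle\big|\le\langle\mathsf X_0(\tau_1)\cdots\mathsf X_0(\tau_k)\rangle_{\rm Is}.
$$

By the Trotter formula in the $\mathsf X$-basis, time-ordered $\mathsf X$-correlations are limits of correlations in classical zero-field ferromagnets. They therefore satisfy Newman's inequality. It remains to bound the two-point function.

**Step 2: the decoupled legs.** The case $\nu=0$ is immediate, so let $b_1>0$. On one leg, use the Jordan–Wigner representation
$$
\alpha_{2l-1}=\mathsf Z_1\cdots\mathsf Z_{l-1}\mathsf X_l,\qquad \alpha_{2l}=\mathsf Z_1\cdots\mathsf Z_{l-1}\mathsf Y_l.
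$$
It identifies the isolated leg with one Majorana chain of the bath, and $\mathsf X_1$ with $\alpha_1$. The autocorrelation of its first spin is thus $k_\nu^\beta/b_1^2$. The autocorrelation $K^\beta$ of the isolated center is the first integrand in (3) at $\varepsilon=U/2$, so $K^\beta\le K^{\rm per}$.

**Step 3: coupling the legs.** Multiply the four central bonds by $\theta\in[0,1]$. Let $C_\theta(\tau)$ be the $5\times5$ matrix of time-ordered $\mathsf X$-correlations of the center and its neighbors. Let $J$ be $b_1/2$ times their adjacency matrix. The four-point case of Newman's inequality gives, entrywise,
$$
\partial_\theta C_\theta\le C_\theta*JC_\theta ,
$$
with convolution on the circle.

The series $\overline C_\theta=\sum_j\theta^j(C_0J)^{*j}*C_0$ solves the corresponding equality. It converges uniformly because $\|K^\beta\|_1\|k^\beta_\nu\|_1<1$. All entries are nonnegative and bounded. Grönwall's lemma, applied to the positive part of $C_\theta-\overline C_\theta$, gives $C_1\le\overline C_1$.

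Each excursion from the center contributes $4(b_1/2)^2k_\nu^\beta/b_1^2=k_\nu^\beta$. Hence the central entry of $\overline C_1$ is
$$
\sum_j(K^\beta*k_\nu^\beta)^{*j}*K^\beta\le\mathcal R(\kappa)^{\rm per}.
$$

For general $\nu\ne0$, take finite baths $\nu_j\to\nu$. Their kernels converge uniformly to a positive function, so eventually $k^\beta_{\nu_j}\le(1+\epsilon)\kappa^{\rm per}$. Apply Lemma 3 and let $\epsilon\to0$. ∎

A metallic bath has $\|k_\nu\|_1=\infty$, so Lemma 4 alone cannot exclude it. We therefore split off a part of the bath that is controlled only through its mass.

**Lemma 5 (Split bath).** *Let $\nu=\nu_>+\nu_<$ be a sum of finite baths, realized by two chains, with $\|k_{\nu_>}\|_1<U/4$. Put*
$$
W=\mathcal R(k_{\nu_>}),\qquad w=\|W\|_1,\qquad m=\nu_<(\mathbb R)^{1/2}.
$$
*For $h\ge0$, let $H_h=H-h\chi$ and $r=h+2m$. For $k\ge0$ ordered times,*
$$
Z^{-1}\Big|\operatorname{tr}\big(e^{-(\beta-\tau_1)H_h}\chi\, e^{-(\tau_1-\tau_2)H_h}\chi\cdots\chi\, e^{-\tau_kH_h}\big)\Big|\le e^{\beta wr^2/2}\big(rw+\sqrt R\big)^k,
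$$
*where $R=\max_i\sum_{j\ne i}W^{\rm per}(\tau_i-\tau_j)$. In particular, $Z^{-1}\operatorname{tr}e^{-\beta H_h}\le e^{\beta wr^2/2}$.*

*Proof.* By (10), $H=H_>+H_<+\frac m2\sum_ai\chi_a\eta_a$. Here $H_>$ is the impurity model with bath $\nu_>$, $H_<$ is the other chain, and the $\eta_a$ are the Majorana operators of its first site. The Peierls–Bogoliubov inequality gives $Z\ge Z_>Z_<$.

Expand the trace around $H_>+H_<$. Up to a phase, each term factors into a $\chi$-correlation for $H_>$ and an $\eta$-correlation for $H_<$. The latter has modulus at most one by (4). The former is bounded by Lemma 4, independently of the indices $a$. Each inserted vertex therefore has total weight $h+4\cdot\frac m2=r$.

Now sum over pairings. Pairs of inserted vertices exponentiate to $e^{\beta wr^2/2}$. A prescribed time paired with an inserted vertex contributes $rw$. The sum over pairings of any $2j$ prescribed times is at most $R^j$, by induction on $j$. Summing over the subset of prescribed times that are paired among themselves gives at most $(rw+\sqrt R)^k$. ∎

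### 3.3 Bounds on the spectral measure

The first consequence of Lemma 5 holds at every energy scale and needs no assumption on the bath.

**Theorem 2 (Infrared bound).** *For every ground pair and every $\omega>0$,*
$$
\sqrt U\le\sqrt{2/F_\mu(\omega)}+4\sqrt{F_\nu(\omega)}. \tag{11}
$$

*Proof.* Take first a finite bath and $\beta<\infty$. Define
$$
f=\int_0^{\beta/4}e^{-\omega u}k_\mu^\beta(u)\,du,\qquad h=\sqrt{\omega/f}.
$$
We bound $\operatorname{tr}e^{-\beta H_h}$ from below with a trial vector in the space of Hilbert–Schmidt operators. On this space, let $\mathcal DY=[H,Y]$, and let $\chi$ act by left multiplication. Set
$$
\Omega=Z^{-1/2}e^{-\beta H/2},\qquad \zeta=\int_0^{\beta/4}e^{-u(\omega+\mathcal D)}\chi\Omega\,du,\qquad\xi=\Omega+h\zeta.
$$

We have $\mathcal D\Omega=0$ and $\langle\zeta,\chi\Omega\rangle=f$. Also $(\omega+\mathcal D)\zeta=(1-e^{-\beta(\omega+\mathcal D)/4})\chi\Omega$, so the spectral theorem gives $\langle\zeta,(\omega+\mathcal D)\zeta\rangle\le f$. Under fermion parity, $\Omega$ is even and $\zeta$ is odd. Hence $\|\xi\|^2=1+h^2\|\zeta\|^2$, and
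$$
-\langle\xi,(\mathcal D-h\chi)\xi\rangle=2h^2f-h^2\langle\zeta,\mathcal D\zeta\rangle\ge h^2f+\omega h^2\|\zeta\|^2=\omega\|\xi\|^2 .
$$

Next, note that $e^{-T(\mathcal D-h\chi)}Y=e^{-TH_h}Ye^{TH}$. Jensen's inequality and (4) give
$$
e^{\beta\omega/2}\le\big\langle\xi,e^{-\frac\beta2(\mathcal D-h\chi)}\xi\big\rangle\le(1+h/\omega)^2\big(Z^{-1}\operatorname{tr}e^{-\beta H_h}\big)^{1/2}.
$$
For the second inequality, expand both copies of $\xi$, with integration variables $u,u'\le\beta/4$. By cyclicity, the factor $e^{\beta H/2}$ merges with its neighbors into $e^{-(\beta/2-u-u')H}$, so (4) applies. Thus
$$
\omega(1-\epsilon_\beta)\le\beta^{-1}\log\big(Z^{-1}\operatorname{tr}e^{-\beta H_h}\big),\qquad\epsilon_\beta=\frac4{\beta\omega}\log(1+h/\omega).
$$

Split $\nu$ into its parts on $|\varepsilon|>\omega$ and $|\varepsilon|\le\omega$, and put $y=\|k_{\nu_>}\|_1$. Then
$$
y+\frac{2m^2}\omega=2\int\frac{d\nu}{\max(|\varepsilon|,\omega)}\le4F_\nu(\omega).
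$$
If $y<U/4$, Lemma 5 and (9) yield $(1-\epsilon_\beta)(U/4-y)\le(h+2m)^2/(2\omega)$. Consequently,
$$
(1-\epsilon_\beta)\frac U4\le y+\Big(\frac1{\sqrt{2f}}+\sqrt{\frac{2m^2}\omega}\Big)^2\le\Big(\frac1{\sqrt{2f}}+2\sqrt{F_\nu(\omega)}\Big)^2.
$$
This also holds trivially if $y\ge U/4$. Along the sequence defining a ground pair, $f\to F_\mu(\omega)$ by dominated convergence, and $\epsilon_\beta\to0$. This proves (11). ∎

The second consequence transfers Lemma 4 to zero temperature. It needs a separate argument because the approximating baths may contain very low frequencies with vanishing weight.

**Theorem 3 (Renewal bound).** *If a ground pair satisfies $\|k_\nu\|_1<U/4$, then $k_\mu\le\mathcal R(k_\nu)$.*

*Proof.* Work first in the setting of Lemma 5 with $h=0$. Let $\beta=n\ell$ with an integer $n\ge2$ and $\ell\ge2\tau>0$. The operator
$$
B=e^{-(\ell-\tau)H/2}\chi e^{-\tau H}\chi e^{-(\ell-\tau)H/2}
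$$
is positive semidefinite. Hölder's inequality gives
$$
k_\mu^\beta(\tau)=Z^{-1}\operatorname{tr}\big(e^{-(\beta-\ell)H}B\big)\le\big(Z^{-1}\operatorname{tr}B^n\big)^{1/n}.
$$
Here $Z^{-1}\operatorname{tr}B^n$ is the correlation of $2n$ operators $\chi$ at the times $j\ell$ and $j\ell+\tau$. Since $W$ is nonincreasing in $|\tau|$,
$$
R\le W(\tau)+\sum_{j\in\mathbb Z\setminus\{0\}}\big(W(j\ell)+W(j\ell+\tau)\big)\le W(\tau)+4w/\ell .
$$
Lemma 5 now shows that
$$
k_\mu^\beta(\tau)\le e^{2\ell wm^2}\Big(2mw+\sqrt{W(\tau)+4w/\ell}\Big)^2. \tag{12}
$$

Apply (12) to the sequence defining the ground pair. Split each $\nu_j$ at a fixed $\omega>0$ that is not an atom of $\nu$, and use $\ell_j=\beta_j/\lfloor\beta_j/\ell\rfloor\to\ell$. The kernels of the upper parts converge in $L^1$, because they are dominated by a multiple of $e^{-\omega|\tau|}$. Their limit is at most $k_\nu$.

Hence $k_\mu(\tau)$ obeys (12) with $W=\mathcal R(k_\nu)$, $w=\|W\|_1$ and $m^2=\nu([-\omega,\omega])$. As $\nu(\{0\})=0$, we conclude by letting first $\omega\to0$ and then $\ell\to\infty$. ∎

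A continuity argument in $\omega$ combines the two theorems.

**Corollary 1.** *Let a ground pair satisfy $F_\nu\le\Lambda^2F_\mu$ on $(0,\infty)$, where $U>16\sqrt2\,\Lambda$. Then $W=\mathcal R(k_\nu)$ is defined, $k_\mu\le W$, and $\|W\|_1\le8/U$.*

*Proof.* If $F_\mu(\omega)=8/U$ for some $\omega$, then (11) gives
$$
\sqrt U\le\tfrac12\sqrt U+8\sqrt2\,\Lambda/\sqrt U<\sqrt U,
$$
which is impossible. The function $F_\mu$ is continuous and vanishes at infinity, so $F_\mu<8/U$ on $(0,\infty)$. Therefore $\|k_\nu\|_1\le16\Lambda^2/U<U/32$. Apply Theorem 3 and (9). ∎

## 4 The transition on the Bethe lattice

We now impose $\nu=t^2\mu$. After establishing existence, we treat the two phases and compare the bounds with known approximations.

### 4.1 Existence and the metallic phase

**Theorem 4 (Existence).** *For all $U,t>0$, equations (1) have a solution for every $\beta<\infty$ and a zero-temperature solution.*

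*Proof.* Let $\mathcal P$ be the set of even probability measures with second moment at most $U^2/4+t^2$. It is convex and compact. By Lemma 3, $\mu\mapsto\Phi_\beta(t^2\mu)$ maps $\mathcal P$ continuously into itself. The Schauder–Tychonoff theorem gives a fixed point. Any limit point of these fixed points as $\beta\to\infty$ is a zero-temperature solution. ∎

**Theorem 5 (Metal).** *Every zero-temperature solution of (1) satisfies*
$$
\limsup_{\omega\to0}t^2p_\mu(\omega)^2\ge1-\frac{U^2}{4t^2},\qquad
\liminf_{\omega\to0}t^2p_\mu(\omega)^2\ge1-\frac{U^2}{2t^2}.
$$

*Proof.* By (6) and $p_\nu=t^2p_\mu$,
$$
0\le1-\omega p_\mu-t^2p_\mu^2=\sigma p_\mu\le\sigma(\omega+p_\nu)/t^2 .
$$
The first inequality gives $p_\mu\le1/t$, so $\omega p_\mu\to0$. Both claims now follow from Theorem 1. ∎

Thus, for $U<2t$, every solution is metallic in the sense that its smoothed density of states at the Fermi level does not tend to zero. This excludes both a gap and a pseudogap.

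### 4.2 The insulating phase

**Theorem 6 (Mott insulator).** *Let $U>8t$ and $\gamma=\frac12\sqrt{U^2-8tU}$.*

*(a) Some zero-temperature solution of (1) satisfies $\mu([-\gamma,\gamma])=0$.*

*(b) If $U>16\sqrt2\,t$, every zero-temperature solution satisfies $\mu([-\gamma,\gamma])=0$.*

*Proof.* Consider $\mathcal N(f)=K+t^2K*f*f$ on the set of $f\ge0$ with $\|f\|_1\le1/t$. This map preserves the set and its order, and has Lipschitz constant at most $8t/U<1$. Its fixed point is
$$
u=\sum_{j\ge0}\frac1{j+1}\binom{2j}jt^{2j}K^{*(2j+1)}.
$$
The function $u$ is even, continuous and nonincreasing in $|\tau|$. By (9), $u=\mathcal R(t^2u)$.

The choice of $\gamma$ gives
$$
\int K(\tau)e^{\gamma\tau}d\tau=\frac U{U^2/4-\gamma^2}=\frac1{2t}.
$$
Summing the Catalan series yields $\int u(\tau)e^{\gamma\tau}d\tau=1/t$. If $\mu$ had mass in $[-\gamma,\gamma]$, then $\int k_\mu(\tau)e^{\gamma\tau}d\tau$ would diverge. In both parts it therefore suffices to show $k_\mu\le u$.

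(a) For $\beta<\infty$, the set $\{\mu\in\mathcal P:k_\mu^\beta\le u^{\rm per}\}$ is convex and compact. It contains $\frac12(\delta_{U/2}+\delta_{-U/2})$. By Lemma 4 with $\kappa=t^2u$, it is invariant under $\mu\mapsto\Phi_\beta(t^2\mu)$, so it contains a fixed point. As $\beta\to\infty$, we have $u^{\rm per}(\tau)\to u(\tau)$. Every limit point of these fixed points thus satisfies $k_\mu\le u$.

(b) Corollary 1 with $\Lambda=t$ gives $k_\mu\le W$ and $\|W\|_1\le1/t$. By (9),
$$
W=K+t^2K*k_\mu*W\le\mathcal N(W).
$$
Iterating gives $k_\mu\le W\le\mathcal N^j(W)\to u$. ∎

### 4.3 Comparison with known values

The isolated atom, with $\nu=0$ and $\mu=\frac12(\delta_{U/2}+\delta_{-U/2})$, tests the constants of Section 3. It gives equality in the second bound of Theorem 1, in Theorem 3, and in Theorem 2 as $\omega\to0$.

For the lattice problem, the table compares our bounds with nonrigorous values from the literature.

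| Quantity | Proved here | Numerical or formal value |
|---|---|---|
| Infimum of $U$ admitting a gapped solution | between $2t$ and $8t$ | about $5t$ [5] |
| Supremum of $U$ admitting a metallic solution | between $2t$ and $16\sqrt2\,t$ | about $5.9t$ [5] |
| Gap at large $U$ | at least $U-4t-O(t^2/U)$ | $U-4t+O(t^2/U)$ [8] |

The gap bound agrees with the first two terms of the formal expansion. The value $2t$ is the critical coupling of Hubbard's alloy approximation [1], which Theorem 5 turns into a lower bound for the exact equations.

## 5 General lattices

A general lattice enters DMFT through its noninteracting density of states $\rho$. We assume that $\rho$ is an even probability measure with compact support, second moment $t^2>0$, and
$$
\liminf_{s\to0}p_\rho(s)>0. \tag{13}
$$
Condition (13) says that the noninteracting band is metallic. It holds for nearest-neighbor hopping on the square and cubic lattices.

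There is a compactly supported $\nu_\rho\in\mathcal M$ of mass $t^2$ with $1/S_\rho(z)=z-S_{\nu_\rho}(z)$. The second equation in (1) is replaced by either of the equivalent conditions [4]
$$
S_\mu(z)=S_\rho\big(z-\Sigma(z)\big),\qquad S_\nu(z)=S_{\nu_\rho}\big(z-\Sigma(z)\big). \tag{14}
$$
For the semicircle law, $\nu_\rho=t^2\rho$, and we recover (1).

**Theorem 7 (Mott transition for a general band).** *Under these assumptions, the following statements hold.*

*(a) Solutions exist for every $U>0$, both for $\beta<\infty$ and at zero temperature.*

*(b) If $U<2t$, every zero-temperature solution has $\limsup_{\omega\to0}p_\mu(\omega)>0$. If $U<\sqrt2\,t$, the lower limit is positive as well.*

*(c) There are constants $U_0$ and $M$, depending only on $\rho$, such that for $U\ge U_0$ every zero-temperature solution has $\mu([-U/2+M,\,U/2-M])=0$.*

*Proof.* (a) Given $\nu$, let $\Sigma$ be the self-energy of $(\nu,\Phi_\beta(\nu))$. The function $S_{\nu_\rho}(z-\Sigma(z))$ maps the upper half-plane to the lower one. It is imaginary on the imaginary axis and asymptotic to $t^2/z$ there. Hence it equals $S_{\nu'}$ for some $\nu'\in\mathcal M$ of mass $t^2$.

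Since $0\le\sigma\le U^2/(4\omega)$,
$$
\int\frac{\varepsilon^2\,d\nu'}{\omega^2+\varepsilon^2}=t^2-\omega\,p_{\nu_\rho}(\omega+\sigma)\le\frac C{\omega^2},\qquad C=\frac{t^2U^2}4+\int\varepsilon^2d\nu_\rho .
$$
So $\nu'$ has second moment at most $C$. The map $\nu\mapsto\nu'$ is continuous by Lemma 3. It therefore has a fixed point among the even measures of mass $t^2$ and second moment at most $C$. Both $\nu$ and $\mu$ stay in compact sets as $\beta\to\infty$, and (14) passes to the limit.

(b) With $s=\omega+\sigma(\omega)$, equations (14) read
$$
p_\mu(\omega)=p_\rho(s),\qquad p_\nu(\omega)=p_{\nu_\rho}(s). \tag{15}
$$
Suppose that $p_\mu(\omega)\to0$ along a sequence $\omega\to0$. Then $s\to\infty$ by (13), and $\sigma p_\nu=(s-\omega)p_{\nu_\rho}(s)\to t^2$. Theorem 1 gives $t^2\le U^2/2$. If $p_\mu(\omega)\to0$ along every such sequence, it gives $t^2\le U^2/4$.

(c) The function $p_{\nu_\rho}(s)\le\min(1/p_\rho(s),t^2/s)$ is bounded by (13). Consequently,
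$$
\Lambda^2:=\sup_{s>0}\frac{p_{\nu_\rho}(s)}{p_\rho(s)}=\sup_{s>0}p_{\nu_\rho}(s)\big(s+p_{\nu_\rho}(s)\big)<\infty .
$$
By (15) and (2), $F_\nu\le\Lambda^2F_\mu$. For large $U$, Corollary 1 gives $k_\mu\le W=\mathcal R(k_\nu)$ with $\|W\|_1\le8/U$. In particular,
$$
p_\mu(\omega)=\int_0^\infty\sin(\omega\tau)k_\mu(\tau)\,d\tau\le4/U .
$$
By (13), $s$ is then large, uniformly in $\omega$.

Both $p_\rho(s)=s^{-1}+O(s^{-3})$ and $p_{\nu_\rho}(s)$ are odd analytic functions of $1/s$ near $0$. Inverting the first and using (15), we obtain
$$
p_\nu=\sum_{j\ge0}a_jp_\mu^{2j+1}.
$$
The $a_j$ depend only on $\rho$, and $\psi(x)=\sum|a_j|x^{2j+1}$ converges near $0$.

The integrable function $f_\mu=\frac12\operatorname{sgn}(\cdot)\,k_\mu$ has Fourier transform $ip_\mu$, and likewise for $\nu$. For large $U$, it follows that
$$
f_\nu=\sum_j(-1)^ja_jf_\mu^{*(2j+1)}\quad\text{in }L^1.
$$
Hence $k_\nu\le\psi(W)$, where powers are convolution powers. By (9),
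$$
W\le\mathcal N(W),\qquad\text{now with }\ \mathcal N(f)=K+K*f*\psi(f).
$$
For large $U$, this map preserves the set $\{f\ge0:\|f\|_1\le8/U\}$ and its order, and has Lipschitz constant $O(U^{-2})$. Therefore $k_\mu\le W\le u:=\lim_j\mathcal N^j(0)$.

Choose $M$ with $(4/M)\psi(4/M)\le1$, let $U>2M$, and put $\gamma=U/2-M$. The functional $I(f)=\int f(\tau)e^{\gamma\tau}d\tau$ is multiplicative under convolution, and
$$
I(K)=\frac U{M(U-M)}\le\frac2M.
$$
Thus $I(f)\le4/M$ implies $I(\mathcal N(f))\le4/M$. Monotone convergence gives $I(k_\mu)\le I(u)\le4/M$, so $\mu([-\gamma,\gamma])=0$. ∎

## 6 Conclusions

We have proved that the paramagnetic DMFT equations of the half-filled Hubbard model are solvable with the exact impurity solver. Their zero-temperature solutions are all metallic at weak repulsion and all gapped at strong repulsion. Projecting the bath supplied the two structures behind the proof: nonnegative matrix elements for the metallic bound, and a ferromagnetic comparison model for the insulating bounds.

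Several questions remain open. We have not located the critical couplings, proved uniqueness within either phase, or established the numerically observed coexistence of the two phases. The results concern the symmetric solutions of the DMFT equations. They do not address magnetically ordered solutions or the Hubbard model itself in finite dimensions.

## References

1. J. Hubbard, Electron correlations in narrow energy bands III, *Proc. R. Soc. Lond. A* 281 (1964), 401.
2. W. Metzner and D. Vollhardt, Correlated lattice fermions in $d=\infty$ dimensions, *Phys. Rev. Lett.* 62 (1989), 324.
3. A. Georges and G. Kotliar, Hubbard model in infinite dimensions, *Phys. Rev. B* 45 (1992), 6479.
4. A. Georges, G. Kotliar, W. Krauth and M. J. Rozenberg, Dynamical mean-field theory of strongly correlated fermion systems and the limit of infinite dimensions, *Rev. Mod. Phys.* 68 (1996), 13.
5. R. Bulla, Zero temperature metal-insulator transition in the infinite-dimensional Hubbard model, *Phys. Rev. Lett.* 83 (1999), 136.
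6. S. Kehrein, Density of states near the Mott-Hubbard transition in the limit of large dimensions, *Phys. Rev. Lett.* 81 (1998), 3912.
7. R. M. Noack and F. Gebhard, Mott-Hubbard transition in infinite dimensions, *Phys. Rev. Lett.* 82 (1999), 1915.
8. M. P. Eastwood, F. Gebhard, E. Kalinowski, S. Nishimoto and R. M. Noack, Analytical and numerical treatment of the Mott-Hubbard insulator in infinite dimensions, *Eur. Phys. J. B* 35 (2003), 155.
9. É. Cancès, A. Kirsch and S. Perrin-Roussel, A mathematical analysis of IPT-DMFT, arXiv preprint (2024).
10. U. Brandt and C. Mielsch, Thermodynamics and correlation functions of the Falicov-Kimball model in large dimensions, *Z. Phys. B* 75 (1989), 365.
11. S. Bravyi and D. Gosset, Complexity of quantum impurity problems, *Commun. Math. Phys.* 356 (2017), 451.
12. S. Arunachalam, S. Bravyi, A. Chowdhury, A. Dutt, A. Gheorghiu and Z. Li, Quantum impurity models: easy at equilibrium, universal in motion, arXiv:2610.02130 (2026).
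13. J. Jiang, N. Ju, O. Parekh, C. Rayudu and A. Zhao, Polynomial-time classical and quantum simulation of quantum impurity models, arXiv:2610.02167 (2026).
14. P. Benner, S. Gugercin and S. W. R. Werner, Structure-preserving interpolation of bilinear control systems, arXiv:2005.00795 (2020).
15. K. G. Wilson, The renormalization group: critical phenomena and the Kondo problem, *Rev. Mod. Phys.* 47 (1975), 773.
16. J. Yoo, S. Chandrasekharan, R. K. Kaul, D. Ullmo and H. U. Baranger, On the sign problem in the Hirsch–Fye algorithm for impurity problems, *J. Phys. A* 38 (2005), 10307.
17. D. Guerci and M. Fabrizio, Unbinding slave spins in the Anderson impurity model, *Phys. Rev. B* 96 (2017), 201106(R).
18. A. M. Tsvelik, Majorana fermion realization of a two-channel Kondo effect in a junction of three quantum Ising chains, *Phys. Rev. Lett.* 110 (2013), 147202.
19. C. M. Newman, Gaussian correlation inequalities for ferromagnets, *Z. Wahrsch. Verw. Gebiete* 33 (1975), 75.
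20. B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Commun. Math. Phys.* 77 (1980), 111.
21. J. Fröhlich and E. H. Lieb, Phase transitions in anisotropic lattice spin systems, *Commun. Math. Phys.* 60 (1978), 233.
22. R. Bulla, A. C. Hewson and Th. Pruschke, Numerical renormalization group calculations for the self-energy of the impurity Anderson model, *J. Phys.: Condens. Matter* 10 (1998), 8365.
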